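\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{defin}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{rema}[theorem]{Remark}

\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\one}{\mathbf 1}
\newcommand{\oj}{\overline J}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}

\title{The Quantum Double and the\\ Supertransitivity of Subfactors}
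\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A subfactor is $k$-supertransitive if its principal graph begins with an unbranched chain of $k$ edges. It is a problem of Jones to decide how large $k$ can be at index above $4$, if the Temperley--Lieb--Jones invariants are excluded. Bounds are known up to index $21/4$, where there is a complete classification, and for special families of graphs. We prove a bound at every index, assuming only finite depth.

Consider a $k$-supertransitive subfactor of finite depth and index $d>1$, and let $h$ be the degree of the algebraic integer $d$. (i) We show that $k<864\,d^2h\log^2(8dh)$. (ii) At most $4d-6$ of the primes $p\le k$ split completely in $\QQ(d)$, so that $k=O(d\log d)$ if $d$ is an integer. (iii) If $d>4$ and the principal graph has $b$ branch vertices, then $k=O(b\,d^2\log^3(bd))$. (iv) The Temperley--Lieb--Jones invariants of index $\ge4$ are not limits of finite depth invariants of the same index. The same holds for the invariants coming from connected compact Lie groups and their $q$-deformations. The proofs compare the distribution of the twists in the quantum double with its Galois conjugates.
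\end{abstract}

\section{Introduction}

Let $G$ be a closed subgroup of $SU(2)$. The eigenvalues of a random element of $G$, acting on $\End(\CC^2)$ by conjugation, are distributed according to a measure of mass $4$ on the unit circle. For $G=SU(2)$ this measure is
\[ 2\delta_1+(2-2\cos t)\,\frac{dt}{2\pi}. \]
For finite $G$ it is carried by roots of unity and gives equal mass to roots of equal order. Since the roots of large order are evenly spread, such measures cannot converge to one with a non-constant density. Thus a finite subgroup can imitate $SU(2)$ only up to a bounded tensor power. The purpose of this paper is to make this argument work for subfactors. There are no group elements in that setting, but the twists of the quantum double can take the place of their eigenvalues.

\begin{defin}
A subfactor $N\subset M$ of finite index is $k$-supertransitive, $k\ge1$, if the vertices of its principal graph at distance $\le k$ from the distinguished vertex $*$ span a chain of $k$ simple edges beginning at $*$.
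\end{defin}

Thus $1$-supertransitive means irreducible, and $k$-supertransitivity implies that the first $k$ relative commutants contain nothing but Temperley--Lieb elements. The notion is due to Jones, cf.\ \cite{jones}, and is a subfactor analogue of multiple transitivity of permutation groups. Below index $4$ the graphs $A_n$ realize every $k$. At every index $\ge4$ there is the Temperley--Lieb--Jones invariant, with principal graph $A_\infty$ \cite{popa}, which has infinite depth. Apart from it, no example of index $>4$ is known with $k>7$, the value attained by the extended Haagerup subfactor \cite{bmps}. Whether there is any upper bound is one of the well known questions of the subject, cf.\ \cite{jones,jms}. Our main result is that there is one at every index.

\begin{theorem}\label{main}
Let $N\subset M$ be a $k$-supertransitive subfactor of finite depth and finite index $d>1$, and put $h=[\QQ(d):\QQ]$. Then:
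\begin{itemize}
\item[(i)] $k<864\,d^2\,h\,\log^2(8dh)$.
\item[(ii)] At most $4d-6$ of the primes $p\le k$ split completely in $\QQ(d)$. In particular, if $d$ is an integer then $k$ is smaller than the $(4d-5)$-th prime.
\end{itemize}
\end{theorem}

Nothing is assumed about the principal graph beyond depth $k$, except that it is finite. For instance, at index $6$ there are infinitely many standard invariants of finite depth and no classification is in sight, but (ii) gives $k\le66$ for all of them. The subfactors with graph $A_{p-1}$, $p\geq 5$ prime, have $d<4$, $k=p-2$ and $h=(p-1)/2$. Hence the dependence on $h$ in (i) is optimal up to the logarithm.

We stress that the theorem does not answer Jones' question in full. Our bounds depend on $d$, through both its size and its degree. We do not know whether one constant works for all $d>4$, and we prove nothing about infinite depth. Cf.\ Remark \ref{limits}.

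We briefly describe what was known. The standard invariants of index at most $21/4$ have been classified \cite{jms,amp}, so that in this range $k$ can be read off from a list. Asaeda and Yasuda \cite{ay} used the cyclotomicity of the index to exclude all but two members of Haagerup's first series of candidate graphs. Calegari, Morrison and Snyder \cite{cms} extended this to the graphs obtained by attaching a long chain to any \emph{fixed} finite graph, see also \cite{pt}. Calegari and Guo \cite{cg} allowed several chains. These methods show that the norm of a given graph has the wrong arithmetic. They give no information when the index is an admissible number, such as an integer, and the graph is unknown. To our knowledge no bound was available at any index above $21/4$ at which irreducible subfactors of finite depth exist. In combinatorics, the nearest relative of Theorem \ref{main} is the boundedness of the girth of distance-regular graphs of fixed valency $\geq 3$, which is part of the Bannai--Ito conjecture \cite{bdkm}.

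Our proof takes place in the quantum double $\cZ(\cC)$ of the even part $\cC$ of the subfactor, which is a modular category by M\"uger's theorem \cite{mue2}, see also \cite{izumi}. By a formula of Ng and Schauenburg \cite{ns}, the traces of the rotations on the relative commutants are the Fourier coefficients of a positive measure carried by the twists of $\cZ(\cC)$. For a $k$-supertransitive subfactor the coefficients up to order $k$ are those of
\begin{equation}\label{tlmeasure}
2\delta_1+(d-2-2\cos t)\,\frac{dt}{2\pi}.
\end{equation}
On the other hand the twists are roots of unity and the masses lie in $\QQ(d)$. We show that these two facts are incompatible when $k$ is large. The idea of obtaining obstructions from traces of powers of the twist on induced objects is due to Ostrik \cite{ostrik}, and it was developed further by H.\ Larson \cite{larson}. They use the first two powers, for categories of a fixed small rank. Here we use a long range of powers together with an average over a Galois group, and this makes the result independent of the rank.

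The paper is organized as follows. Section \ref{sec-prelim} fixes the notation and states the results we quote on the quantum double. In Section \ref{sec-measure} we introduce the twist measure and use the two even parts of the subfactor to find an atom of mass almost $2$ at the point $1$. Section \ref{sec-galois} contains two estimates for measures on roots of unity and involves no categories. Theorem \ref{main} is proved in Section \ref{sec-proof}. In Section \ref{sec-appl} we give applications to principal graphs and to the approximation of standard invariants. The appendix treats semisimple Hopf algebras, for which no $*$-structure is needed.

\section{Preliminaries}\label{sec-prelim}

\subsection{Some definitions and notations}

Throughout, $N\subset M$ is an irreducible subfactor of finite depth and finite index $d>1$, with principal graph $\Gamma$. We describe it in the language of \cite{mue1,mue2}. It gives rise to a semisimple $*$-2-category $\cE$ with two objects $\fA,\fB$, generated by a simple 1-morphism $J\colon\fB\to\fA$ of dimension $\sqrt d$ and its conjugate $\oj$. The two even parts
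\[ \cC=\End_\cE(\fA),\qquad \cD=\End_\cE(\fB) \]
are unitary fusion categories, generated by $Q=J\oj$ and by $\oj J$, respectively. They always carry the spherical structures with positive dimensions. We write $d(X)$ for the dimension of $X$, so that $d(Q)=d$, and
\[ D=\dim\cC=\dim\cD \]
for the sum of the squared dimensions of the simple objects. The second equality is proved in \cite{mue1}.

The dimension of $P_j=\Hom(\one,Q^{\otimes j})$ is the number of closed walks of length $2j$ in $\Gamma$ that start at $*$. The rotation $\rho_j\colon P_j\to P_j$ moves one factor $Q$ from one end to the other by means of the duality morphisms, and it satisfies $\rho_j^j=\id$. Its trace
\[ \nu_j=\Tr\rho_j,\qquad j\ge1, \]
is by definition the $j$-th Frobenius--Schur indicator $\nu_j(Q)$ of \cite{ns}. The same definition gives $\nu_j(Y)$ for any object $Y$ of a spherical category.

\begin{lemma}\label{rot}
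If the subfactor is $k$-supertransitive, then $\nu_1=1$ and $\nu_j=2$ for $2\le j\le k$.
\end{lemma}

\begin{proof}
Let $j\le k$. A closed walk of length $2j$ at $*$ stays in the initial chain, so $\dim P_j$ is the $j$-th Catalan number. Define quantum integers by $[2]=\sqrt d$. Then $[1],\dots,[k+1]$ are the dimensions of the vertices of the chain and are non-zero. Hence the Temperley--Lieb diagrams with $2j$ boundary points have a non-degenerate Gram matrix, cf.\ \cite[Chapter 2]{ghj}, and they form a basis of $P_j$.

The map $\rho_j$ permutes this basis, rotating each diagram by two boundary points. Thus $\nu_j$ is the number of invariant diagrams. Every diagram joins some pair $i,i+1$ of neighbouring points. An invariant diagram then joins $i+2t$ to $i+2t+1$ for all $t$, the indices being read modulo $2j$. This leaves exactly two diagrams if $j\ge2$, and one if $j=1$.
\end{proof}

\begin{lemma}\label{field}
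The dimensions of all objects of $\cC$ lie in $K=\QQ(d)$. Moreover $d\ge2$ and $D\ge2$. If the subfactor is $k$-supertransitive, then $D^2\ge k+1$.
\end{lemma}

\begin{proof}
The matrix of multiplication by $Q$ in the Grothendieck ring of $\cC$ has non-negative integer entries, and it is irreducible since $Q$ generates $\cC$. The dimensions of the simple objects form a positive eigenvector with eigenvalue $d$. By the Perron--Frobenius theorem the eigenspace is one dimensional. It is defined over $K$, and $d(\one)=1$, which proves the first claim.

The object $Q$ contains $\one$ exactly once and has dimension $>1$, so it has a second simple summand. This gives $d\ge2$ and $D\ge2$. Finally, a chain of $k$ edges beginning at $*$ has at least $(k+1)/2$ even vertices. Hence $D\ge(k+1)/2$ and $D^2\ge2D\ge k+1$.
\end{proof}

\subsection{The quantum double and the indicators}

For a simple object $Z$ of a quantum double we denote by $\omega(Z)$ the scalar by which its twist acts. If $Y$ is an object of the underlying category, $[Z:Y]$ is the dimension of $\Hom(Z,Y)$, the half braiding of $Z$ being forgotten. Sums over $Z$ run over the isomorphism classes of simple objects of the double.

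\begin{theorem}\label{known}
Let $\mathcal F$ be a spherical fusion category over $\CC$ with positive dimensions.
\begin{itemize}
\item[(a)] The double $\cZ(\mathcal F)$ is modular \cite[Theorem 1.2]{mue2}, and all $\omega(Z)$ are roots of unity \cite{vafa,etingof}.
\item[(b)] For every $Y\in\mathcal F$ and $j\ge1$ we have
\begin{equation}\label{nsformula}
d(Y)=\frac1{\dim\mathcal F}\sum_Z[Z:Y]\,d(Z),\qquad
\nu_j(Y)=\frac1{\dim\mathcal F}\sum_Z[Z:Y]\,d(Z)\,\omega(Z)^j .
\end{equation}
\end{itemize}
\end{theorem}

The first formula in (b) computes the dimension of $\bigoplus_Z[Z:Y]Z$. This is the value at $Y$ of the adjoint of the forgetful functor \cite[Proposition 8.1]{mue2}, and its underlying object is $\bigoplus_XX\otimes Y\otimes\overline X$, with $X$ simple \cite[Proposition 5.4]{eno}. The second formula is \cite[Theorem 4.1]{ns}. We choose the sense of the rotation as in that paper.

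We also need the Morita invariance of the double, in the following form. Regard $\cE$ as an indecomposable multi-fusion category with unit $\one_\fA\oplus\one_\fB$. An object of its center has the form $Z=Z_\fA\oplus Z_\fB$ with $Z_\fA\in\cC$ and $Z_\fB\in\cD$, and its half braiding includes isomorphisms
\[ e(J)\colon Z_\fA J\to JZ_\fB,\qquad e(\oj)\colon Z_\fB\oj\to\oj Z_\fA . \]
The restrictions $Z\mapsto Z_\fA$ and $Z\mapsto Z_\fB$ are braided equivalences
\begin{equation}\label{morita}
\cZ(\cC)\simeq\cZ(\cE)\simeq\cZ(\cD),
\end{equation}
see \cite[Theorem 2.5.1]{kz}. A fusion category has at most one spherical structure with positive dimensions \cite[Proposition 8.23]{eno}. Therefore these equivalences preserve dimensions and twists, and we use them to identify the three categories.

\section{The Twist Measure of a Subfactor}\label{sec-measure}

\subsection{Definition and Fourier coefficients}

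All measures in what follows have finite support in the unit circle. We write $\mu(\zeta)$ for the mass of the point $\zeta$, and
\[ \wh\mu(j)=\sum_\zeta\mu(\zeta)\,\zeta^j,\qquad j\in\ZZ. \]

\begin{defin}
The twist measure of an object $Y\in\cC$ is
\[ \mu_Y=\frac1D\sum_Z[Z:Y]\,d(Z)\,\delta_{\omega(Z)} . \]
\end{defin}

\begin{lemma}\label{basic}
The measure $\mu_Q$ is positive, it is carried by roots of unity, and its masses lie in $K$. We have $\wh\mu_Q(0)=d$ and $\wh\mu_Q(j)=\nu_j$ for $j\ge1$. The field $K$ is contained in a cyclotomic field.
\end{lemma}

\begin{proof}
The number $d(Z)$ is the dimension of the underlying object in $\cC$. Thus $d(Z)$ and $D$ lie in $K$ by Lemma \ref{field}, and the statements on $\mu_Q$ follow from Theorem \ref{known}. If $m$ is a common multiple of the orders of the twists, then $d=\wh\mu_Q(m)=\Tr\rho_m$ is a sum of $m$-th roots of unity.
\end{proof}

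\begin{rema}
The cyclotomicity of the index is of course well known, cf.\ \cite{eno}. If $\cC$ is the representation category of a finite group $G$, then $\nu_j(Y)$ is the average of $\chi_Y(g^j)$ over $G$. In this case $\mu_Y$ is the distribution of the eigenvalues of a random element, as in the Introduction.
\end{rema}

\subsection{The atom at $1$}

Each of the two even parts contributes mass $1$ to $\mu_Q$ at the point $1$. The next lemma shows that these contributions overlap only in the unit object.

\begin{lemma}\label{two}
If $Z\not\cong\one$ is a simple object of $\cZ(\cE)$, then
\[ [Z_\fA:Q]\ \ge\ [Z_\fA:\one_\fA]+[Z_\fB:\one_\fB]. \]
\end{lemma}

\begin{proof}
By duality $\Hom(Z_\fA,J\oj)\cong\Hom(Z_\fA J,J)$. It therefore suffices to prove that the linear map
\begin{align*}
\Hom(Z_\fA,\one_\fA)\oplus\Hom(Z_\fB,\one_\fB)&\longrightarrow\Hom(Z_\fA J,J),\\
(f,g)&\longmapsto f\otimes\id_J-(\id_J\otimes g)\circ e(J)
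\end{align*}
is injective. Let $(f,g)$ be in its kernel and put $u=f\oplus g\colon Z\to\one$. Consider the class of all $Y\in\cE$ for which
\begin{equation}\label{central}
u\otimes\id_Y=(\id_Y\otimes u)\circ e(Y).
\end{equation}
It contains $J$. By naturality and the braid relation for $e$ it is closed under direct sums, subobjects and tensor products. It is also closed under conjugates. Indeed, (\ref{central}) is equivalent to
\[ (u\otimes\id_Y)\circ e(Y)^{-1}=\id_Y\otimes u, \]
and bending the two $Y$-legs by the duality morphisms turns $e(Y)^{-1}$ into $e(\overline Y)$, cf.\ \cite[Lemma 3.8]{mue2}. The result is (\ref{central}) for $\overline Y$.

Since $J$ and $\oj$ generate $\cE$, equation (\ref{central}) holds for all $Y$. This says that $u$ is a morphism in $\cZ(\cE)$. As $Z$ is simple and not isomorphic to $\one$, we conclude that $u=0$.
\end{proof}

\begin{prop}\label{kappa}
The measure $\kappa=\mu_Q-(2-D^{-1})\,\delta_1$ is positive and has masses in $K$. Its Fourier coefficients are
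\[ \wh\kappa(0)=d-2+D^{-1},\qquad \wh\kappa(j)=\nu_j-2+D^{-1}\quad(j\ge1). \]
In particular $\wh\kappa(0)\le d-\frac32$ and $\wh\kappa(1)=-1+D^{-1}\le-\frac12$. If the subfactor is $k$-supertransitive, then $\wh\kappa(j)=D^{-1}$ for $2\le j\le k$.
\end{prop}

\begin{proof}
Apply (\ref{nsformula}) to the unit of $\cC$. Since $d(\one)=\nu_1(\one)=1$, we obtain
\[ \sum_Z[Z_\fA:\one_\fA]\,d(Z)=D=\sum_Z[Z_\fA:\one_\fA]\,d(Z)\,\omega(Z). \]
Hence $\omega(Z)=1$ whenever $[Z_\fA:\one_\fA]>0$. The same holds for $\cD$ and $[Z_\fB:\one_\fB]$. For $Z=\one$ the inequality of Lemma \ref{two} fails by exactly $1$. Using (\ref{morita}) we therefore find
\[ D\,\mu_Q(1)\ \ge\ \sum_Z\bigl([Z_\fA:\one_\fA]+[Z_\fB:\one_\fB]\bigr)\,d(Z)-1\ =\ 2D-1 . \]
This proves positivity. We have $\nu_1=\dim P_1=1$ by irreducibility, and the remaining statements follow from Lemmas \ref{rot}, \ref{field} and \ref{basic}.
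\end{proof}

\section{Galois Averages of Roots of Unity}\label{sec-galois}

In this section $K$ is any real abelian number field, $h$ is its degree, and $\kappa$ is any positive measure which is carried by finitely many roots of unity and has masses in $K$. Choose $m$ such that $K\subset\QQ(e^{2\pi i/m})$ and such that $\kappa$ is carried by the $m$-th roots of unity. Let $H\subset(\ZZ/m)^\times$ be the subgroup fixing $K$. It has index $h$. For $\zeta^m=1$ we put
\[ T(\zeta)=\frac1{|H|}\sum_{a\in H}\zeta^a . \]
Clearly $|T(\zeta)|\le1$. The masses of $\kappa$ are fixed by $H$, so averaging the definition of $\wh\kappa(j)$ over $H$ gives
\begin{equation}\label{average}
\wh\kappa(j)=\sum_\zeta\kappa(\zeta)\,T(\zeta^j)\qquad\text{whenever }\wh\kappa(j)\in K.
\end{equation}

\subsection{Split primes}

\begin{lemma}\label{local}
Let $p$ be a prime which splits completely in $K$, and let $\zeta^m=1$. If $p\nmid\ord\zeta$, then $T(\zeta^p)=T(\zeta)$. If $p\mid\ord\zeta$, then $|T(\zeta)|\le1/(p-1)$.
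\end{lemma}

\begin{proof}
Write $m=p^rm'$ with $p\nmid m'$. By assumption $H$ contains the decomposition group of $p$. This group consists of the $a\in(\ZZ/m)^\times$ that are congruent to a power of $p$ modulo $m'$. If $p\nmid\ord\zeta$, it follows that $\zeta^p=\zeta^a$ for some $a\in H$, which gives the first claim.

Otherwise write $\zeta=\zeta'\zeta''$, where $\zeta'$ has order prime to $p$ and $\zeta''$ has order $p^t>1$. The average of $\zeta^a$ over the subgroup $\{a\equiv1\bmod m'\}$ of $H$ is $\zeta'$ times the average of the primitive $p^t$-th roots of unity. The latter average is $-1/(p-1)$ for $t=1$ and zero for $t>1$.
\end{proof}

\begin{prop}\label{sieve}
Let $S$ be a set of $s\ge1$ primes, each of which is larger than $s$ and splits completely in $K$. Assume that $\wh\kappa(1)$ and all $\wh\kappa(p)$, $p\in S$, lie in $K$. Then
\[ \Bigl|\,\wh\kappa(1)-\frac1s\sum_{p\in S}\wh\kappa(p)\Bigr|\ \le\ \frac{2\,\wh\kappa(0)}{s}. \]
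\end{prop}

\begin{proof}
In view of (\ref{average}) and the positivity of $\kappa$ it suffices to show that
\[ \Bigl|\,T(\zeta)-\frac1s\sum_{p\in S}T(\zeta^p)\Bigr|\le\frac2s \]
for every $\zeta$. If at most one $p\in S$ divides $\ord\zeta$, then by Lemma \ref{local} at most one of the differences $T(\zeta)-T(\zeta^p)$ is non-zero, and it has absolute value $\le2$. If at least two primes of $S$ divide $\ord\zeta$, then $\zeta$ and all the $\zeta^p$ have order divisible by some prime of $S$. By Lemma \ref{local} all values of $T$ that occur are then bounded by $1/s$.
\end{proof}

\subsection{A mean square estimate}

The size of the first split primes depends on the conductor of $K$. We now prove an estimate which involves only the degree. Let $X$ be the group of the $h$ characters of $(\ZZ/m)^\times$ that are trivial on $H$, and let $f_\chi$ be the conductor of $\chi\in X$. Euler's function is denoted by $\varphi$.

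\begin{lemma}\label{gauss}
Let $n\mid m$. Then $|T(\zeta)|\le2hn^{-1/4}$ for every $\zeta$ of order $n$, and
\[ \sum_{\ord\zeta=n}|T(\zeta)|^2\ \le\sum_{\chi\in X,\ f_\chi\mid n}\frac{f_\chi}{\varphi(n)} . \]
\end{lemma}

\begin{proof}
The characteristic function of $H$ is $h^{-1}\sum_{\chi\in X}\chi$. Therefore
\[ T=\sum_{\chi\in X}T_\chi,\qquad T_\chi(\zeta)=\frac1{\varphi(m)}\sum_{a\in(\ZZ/m)^\times}\chi(a)\,\zeta^a . \]
Let $\ord\zeta=n$. If $f_\chi\nmid n$, then $\chi$ is non-trivial on the kernel of $(\ZZ/m)^\times\to(\ZZ/n)^\times$, and $T_\chi(\zeta)=0$. If $f_\chi\mid n$, then $\varphi(n)T_\chi(\zeta)$ is a Gauss sum for the character modulo $n$ defined by $\chi$. Its absolute value is $0$ or $\sqrt{f_\chi}$, cf.\ \cite[Section 3.4]{ik}. Thus
\begin{equation}\label{tchi}
|T_\chi(\zeta)|\le\sqrt{f_\chi}\,/\varphi(n),
\end{equation}
and $|T(\zeta)|\le h\sqrt n/\varphi(n)$.

For a prime power $p^t>1$ we have $\varphi(p^t)/p^{3t/4}\ge p^{1/4}(1-1/p)$. This exceeds $0.59$ for $p=2$, exceeds $0.87$ for $p=3$, and exceeds $1$ for $p\ge5$. Hence $\varphi(n)\ge\frac12n^{3/4}$, which proves the first claim.

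Since $T_\chi(\zeta^a)=\overline{\chi(a)}\,T_\chi(\zeta)$, the functions $T_\chi$ are mutually orthogonal on the set of roots of order $n$. This set has $\varphi(n)$ elements, so the second claim follows from (\ref{tchi}).
\end{proof}

\begin{prop}\label{atoms}
Let $d\ge2$ be a real number with $\wh\kappa(0)\le d$. Assume that $\wh\kappa(1)\in K$ and $|\wh\kappa(1)|\ge\frac12$. Then
\[ \sum_\zeta\kappa(\zeta)^2\ \ge\ \frac1{864\,h\,\log^2(8dh)} . \]
\end{prop}

\begin{proof}
Put $L=\log(8dh)$ and $B=(8dh)^4$. By Lemma \ref{gauss} we have $|T(\zeta)|\le1/(4d)$ if $\ord\zeta>B$. These roots contribute at most $\frac14$ to (\ref{average}) with $j=1$, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{cs}
\frac1{16}\ \le\ \Bigl(\sum_\zeta\kappa(\zeta)^2\Bigr)\Bigl(\sum_{\ord\zeta\le B}|T(\zeta)|^2\Bigr).
\end{equation}
By Lemma \ref{gauss} and $\varphi(fr)\ge\varphi(f)\varphi(r)$, the second factor is at most
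\[ \sum_{\chi\in X,\ f_\chi\le B}\frac{f_\chi}{\varphi(f_\chi)}\ \sum_{r\le B}\frac1{\varphi(r)} . \]
If $f\le B$ has $t$ distinct prime factors, then $f/\varphi(f)\le\prod_{i=1}^t\frac{i+1}i=t+1\le1+\log_2B$. Moreover, $r/\varphi(r)$ is the sum of $1/\varphi(u)$ over the squarefree divisors $u$ of $r$. Therefore
\[ \sum_{r\le B}\frac1{\varphi(r)}\ \le\ (1+\log B)\prod_p\Bigl(1+\frac1{p(p-1)}\Bigr)\ \le\ 2\,(1+\log B), \]
the product being $1.943\ldots$. Since $\log B=4L$ and $L\ge\log16$, the second factor in (\ref{cs}) is at most
\[ h\Bigl(1+\frac{4L}{\log2}\Bigr)(2+8L)\ \le\ h\cdot6.14\,L\cdot8.73\,L\ \le\ 54\,hL^2 . \]
The claim follows from $16\cdot54=864$.
\end{proof}

\section{The Bound on the Supertransitivity}\label{sec-proof}

We return to the subfactor and to the measure $\kappa$ of Proposition \ref{kappa}. The following inequality assumes no supertransitivity. It says that the rotation traces must differ from their Temperley--Lieb values in the quadratic mean, over every sufficiently long initial range.

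\begin{theorem}\label{ineq}
For every irreducible subfactor of finite depth and index $d>1$, and for every $k\ge1$,
\[ (d-2+D^{-1})^2+2\sum_{j=1}^k\Bigl(1-\frac j{k+1}\Bigr)\,\bigl|\nu_j-2+D^{-1}\bigr|^2\ \ge\ \frac{k+1}{864\,h\,\log^2(8dh)} . \]
\end{theorem}

\begin{proof}
On the unit circle consider the Fej\'er kernel
\[ F(z)=\Bigl|\frac1{k+1}\sum_{j=0}^kz^j\Bigr|^2=\frac1{k+1}\sum_{|j|\le k}\Bigl(1-\frac{|j|}{k+1}\Bigr)z^j . \]
It is non-negative and $F(1)=1$. Since $\kappa$ is positive, we have
\[ \sum_\zeta\kappa(\zeta)^2\ \le\ \sum_{\zeta,\xi}\kappa(\zeta)\kappa(\xi)F(\zeta/\xi)\ =\ \frac1{k+1}\sum_{|j|\le k}\Bigl(1-\frac{|j|}{k+1}\Bigr)|\wh\kappa(j)|^2 . \]
By Proposition \ref{kappa} and Lemma \ref{basic} the assumptions of Proposition \ref{atoms} are satisfied. That proposition bounds the left hand side from below. It remains to insert the values of $\wh\kappa(j)$, using $|\wh\kappa(-j)|=|\wh\kappa(j)|$.
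\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(i) By Lemmas \ref{rot} and \ref{field}, the left hand side of the inequality in Theorem \ref{ineq} is at most
\[ \bigl(d-\tfrac32\bigr)^2+2+\frac k{D^2}\ \le\ \bigl(d-\tfrac32\bigr)^2+3\ \le\ d^2, \]
where we used $d\ge2$. Thus $k+1\le864\,d^2h\log^2(8dh)$.

(ii) Let $t$ be the number of primes $\le k$ that split completely in $K$. We may assume $t\ge1$. Let $S$ consist of the largest $s=\lceil t/2\rceil$ of them. Each member of $S$ has at least $\lfloor t/2\rfloor$ primes below it, so it is at least $\lfloor t/2\rfloor+2>s$. By Proposition \ref{kappa} we have $\wh\kappa(1)=D^{-1}-1$ and $\wh\kappa(p)=D^{-1}$ for $p\in S$, and these numbers lie in $K$. Proposition \ref{sieve} now gives $1\le(2d-3)/s$. Hence $t\le2s\le4d-6$. If $d$ is an integer, then $K=\QQ$ and every prime splits completely.
\end{proof}

\begin{rema}\label{limits}
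To remove the degree from the bound when $d>4$, one needs more than the properties of $\kappa$ used here. Let $p$ be a large prime and let $c\ge2$ belong to $\QQ(\cos(2\pi/p))$. The masses $(c-\zeta-\zeta^{-1})/p$ on the $p$-th roots of unity are non-negative and lie in this field. The corresponding Fourier coefficients are $c,-1,0,\dots,0$ up to order $p-2$. These are the coefficients of the continuous part of (\ref{tlmeasure}) with $d=c+2$.
\end{rema}

\section{Applications}\label{sec-appl}

\subsection{Principal graphs}

Above index $4$ the degree of the index can be estimated from the shape of the graph. Call a vertex of $\Gamma$ a branch vertex if its valency, counted with multiplicities, is at least $3$.

\begin{theorem}\label{branch}
There is an absolute constant $C$ with the following property. If a $k$-supertransitive subfactor of finite depth has index $d>4$, and its principal graph has $b$ branch vertices, then
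\[ k\ \le\ C\,b\,d^2\log^3(bd). \]
\end{theorem}

\begin{proof}
Deleting the branch vertices leaves a graph with valencies $\le2$, whose norm is $\le2$. By interlacing, the adjacency matrix of $\Gamma$ has at most $b$ eigenvalues larger than $2$. In particular $b\ge1$, since $\sqrt d$ is such an eigenvalue. Every Galois conjugate $d'$ of $d$ is the square of an eigenvalue, and the spectrum is symmetric because $\Gamma$ is bipartite. Thus $0\le d'\le d$, and at most $b$ of the conjugates exceed $4$.

The polynomial
\[ \prod_{d'}\bigl(t^2-(d'-2)t+1\bigr) \]
is monic of degree $2h$ with integer coefficients. A factor with $d'\le4$ has both roots on the unit circle. A factor with $d'>4$ has exactly one root outside it, and this root is smaller than $d$. The Mahler measure of the polynomial is therefore at most $d^b$. Let $x>1$ solve $x+x^{-1}=d-2$. Every root is conjugate to $x$ or to $x^{-1}$, so all roots have the same absolute logarithmic height $\mathrm{ht}(x)$. It follows that
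\[ 2h\cdot\mathrm{ht}(x)\le b\log d . \]

By a theorem of Amoroso and Zannier \cite{az} there is an absolute constant $c_0>0$ such that $\mathrm{ht}(\alpha)\ge c_0$ for every non-zero algebraic number $\alpha$ which is not a root of unity and has degree at most $2$ over an abelian extension of $\QQ$. By Lemma \ref{basic} this applies to $x$. Thus $h\le b\log d/(2c_0)$, and the claim follows from Theorem \ref{main}(i).
\end{proof}

\begin{coro}
For every $v$ there is $c_v>0$ with the following property. A finite principal graph of norm $>2$, whose valencies are at most $v$ and which begins with a chain of $k\ge2$ edges, has at least $c_v\,k/\log^3k$ branch vertices.
\end{coro}

\begin{proof}
We have $d\le v^2$. If $b\ge k$ there is nothing to prove, and otherwise Theorem \ref{branch} gives $k\le Cbv^4\log^3(kv^2)$.
\end{proof}

In the families considered in \cite{ay,cms,cg}, both the valencies and the number of branch vertices are bounded. The corollary bounds the length of the initial chain in every family of norm $>2$ with bounded valencies and $b=o(k/\log^3k)$, whatever the rest of the graph looks like.

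\subsection{Approximation by finite depth}

The spaces $P_j$ and the rotations $\rho_j$ are also defined for irreducible subfactors of infinite depth. We say that two standard invariants agree up to depth $k$ if for each $j\le k$ there is a linear isomorphism between their spaces $P_j$ which intertwines the rotations. This is weaker than an isomorphism of the truncated planar algebras. An invariant is a limit of finite depth invariants of the same index if, for every $k$, it agrees up to depth $k$ with one of them.

\begin{prop}\label{nolimit}
Consider an irreducible standard invariant of index $d>1$. Suppose that there is an integer $r\ge2$ such that $\nu_p=r$ for all sufficiently large primes $p$. Then it is not a limit of finite depth invariants of the same index.
\end{prop}

\begin{proof}
Suppose it is. Then $K=\QQ(d)$ is an abelian number field by Lemma \ref{basic}, and infinitely many primes split completely in it. Choose an integer $s>2d$ and a set $S$ of $s$ such primes, all larger than $s$ and so large that $\nu_p=r$. Take a finite depth invariant of index $d$ which agrees with the given one up to depth $\max S$. Proposition \ref{sieve}, applied to its measure $\mu_Q$, gives $r-1\le2d/s<1$, a contradiction.
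\end{proof}

\begin{coro}
None of the following is a limit of finite depth invariants of the same index.
\begin{itemize}
\item[(i)] The Temperley--Lieb--Jones invariant of index $d\ge4$.
\item[(ii)] The invariant defined by an irreducible representation $V$, $\dim V\ge2$, of a connected compact Lie group $G$.
\item[(iii)] The $q$-deformation of the invariant in (ii), for $G$ simply connected and $q>0$.
\end{itemize}
\end{coro}

\begin{proof}
In case (i) the proof of Lemma \ref{rot} gives $\nu_j=2$ for all $j\ge2$. In case (ii) we have $Q=V\otimes\overline V$ and
\[ \nu_j=\int_G|\chi_V(g^j)|^2\,dg . \]
Apply Weyl's integration formula. The Weyl density is a fixed trigonometric polynomial on the maximal torus, so for large $j$ only the zero weight of $V\otimes\overline V$ contributes. Then $\nu_j$ is the multiplicity of this weight, which is at least $\dim V\ge2$. In case (iii) the spaces $P_j$ and the operators $\rho_j$ depend continuously on $q$. Since $\rho_j^j=\id$, the traces are the same as for $q=1$. In all three cases Proposition \ref{nolimit} applies.
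\end{proof}

\appendix

\section{On Semisimple Hopf Algebras}

The argument with split primes uses the $*$-structure only through the positivity of the dimensions. It therefore applies to semisimple Hopf algebras, whether or not they are Kac algebras. Let $C_k$ be the $k$-th Catalan number.

\begin{prop}
Let $A$ be a semisimple Hopf algebra over $\CC$ and let $V$ be a module of dimension $n\ge2$. If there are more than $4n^2$ primes $\le k$, then
\[ \dim\Hom_A\bigl(\one,(V\otimes V^*)^{\otimes k}\bigr)>C_k . \]
\end{prop}

\begin{proof}
The antipode of $A$ is involutive \cite{lr}. Hence the category of $A$-modules is spherical, and its dimensions are those of the underlying vector spaces. Put $Q=V\otimes V^*$. By Theorem \ref{known} the twist measure $\mu_Q$ is positive, is carried by roots of unity, and has rational masses with sum $n^2$.

Since $n\ge2$, the Temperley--Lieb diagrams are linearly independent in every $P_j=\Hom_A(\one,Q^{\otimes j})$. Suppose that $\dim P_k=C_k$, so that they span $P_k$. For $j\le k$ the space $P_j$ is the image of $P_k$ under evaluation of $k-j$ of the factors $Q$, so the diagrams span $P_j$ as well. As in Lemma \ref{rot} we obtain $\nu_1=1$ and $\nu_j=2$ for $2\le j\le k$.

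Let $t$ be the number of primes $\le k$, and let $S$ consist of the largest $s=\lceil t/2\rceil$ of them. Proposition \ref{sieve} with $K=\QQ$ gives $1\le2n^2/s$. Thus $t\le4n^2$, contrary to the assumption.
\end{proof}

The numbers $C_k$ are the corresponding dimensions for the free orthogonal and free unitary quantum groups $O_n^+$ and $U_n^+$. The proposition says that every finite quantum subgroup of these has additional invariant tensors in a tensor power of order $O(n^2\log n)$.

\end{document}
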